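# Forced Supersolids in Spin-Dependent Hexagonal Lattices beyond Mean-Field Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Phase coherence and localization are competing tendencies of interacting bosons. In a spin-dependent hexagonal lattice they can coexist: one component forms a Mott crystal and imprints its pattern on a condensate of the other. This forced supersolid has been described by mean-field theory. Here we prove that it occurs in the exact ground state of the planar two-component Bose–Hubbard model, with both components mobile and no cutoff on the occupations. For a sufficiently strongly pinned crystal we also locate the transition to the Mott insulator up to universal constants, for every filling of order one or larger and every interspecies repulsion. The transition takes place where the Josephson energy of the modulated gas is comparable to the on-site repulsion $U$. In a balanced mixture with $n$ atoms of each kind per cell, an interspecies repulsion $V\ge2U$ moves the critical tunneling from order $U/n$ to order $\sqrt{UV}$. The central tool is a condensation criterion that needs neither reflection positivity nor knowledge of the phase of the second component.

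---

Mixtures in state-dependent optical lattices allow one quantum gas to act as a lattice for another. Soltan-Panahi *et al.* [1] realized this situation in a hexagonal lattice. They reported a forced supersolid and an admixture-induced shift of the Mott transition, and supported both by Gutzwiller calculations. Cluster mean-field theory later refined the phase diagrams of this lattice [2]. However, Gutzwiller theory has been derived and analyzed rigorously as a limit of large coordination number [3,4], whereas the hexagonal lattice has three neighbors per site. For the many-body problem, Mott phases are accessible by loop expansions [5,6]. Proofs of condensation by reflection positivity concern half-filled hard-core bosons [5,7] or, on the hexagonal lattice, XY spins $S\ge2$ [8]. They need a particle–hole symmetry that the Bose–Hubbard model lacks. A recent proof without reflection positivity treats the dilute one-component hard-sphere gas in three dimensions [9]. In this paper we prove condensation for a two-dimensional mixture, under a condition that is optimal up to a constant factor. From Ref. [9] and its antecedents [10–12] we take the idea of averaging a change of measure over unpredictable paths and bounding its second moment. The multiscale drift of our paths is modeled on Ref. [13]. Our new ingredient is an exact evolution equation for this second moment, which we control using only the positivity of the excitation energy and one local operator inequality.

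## I. Two-component bosons in a spin-dependent hexagonal lattice

We consider $L\times L$ unit cells with periodic boundary conditions, sublattices $A$ and $B$, and graph distance $d$. The Hamiltonian is

$$
\hat H=-\sum_{\langle xy\rangle}\big(Ja_x^\dagger a_y+J_b\,b_x^\dagger b_y+\text{h.c.}\big)
+\sum_x\Big[\frac U2n_x(n_x-1)-\mu^a_xn_x+\varepsilon_x(k_x)+Vn_xk_x\Big].\tag{1}
$$

Here $n_x=a_x^\dagger a_x$, $k_x=b_x^\dagger b_x$ and $\varepsilon_x(k)=U_bk(k-1)/2-\mu_x^bk$. We take $J,J_b,U,U_b>0$ and $V\ge0$. The potentials $\mu^a_x,\mu^b_x$ depend only on the sublattice. This is the model of Ref. [1] with sublattice-independent interactions.

Let $\bar k_A,\bar k_B\ge0$ be integer reference occupations of the $b$ atoms. We split their effect on the $a$ atoms into a static and a fluctuating part,

$$
\mu_x=\mu_x^a-V\bar k_x,\qquad w_x=V(k_x-\bar k_x).
$$

Let $\rho_A,\rho_B\ge0$ minimize the strictly convex function $\sum_{x=A,B}(U\rho_x^2/2-\mu_x\rho_x)-6J\sqrt{\rho_A\rho_B}$. We label the sublattices so that $\rho_A\ge\rho_B$, and **assume throughout that $\rho_A\ge1/4$**. Then $\rho_B>0$ and

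$$
U\rho_x-\frac{3K}{\rho_x}=\mu_x,\qquad K=J\sqrt{\rho_A\rho_B}.\tag{2}
$$

We call $K$ the Josephson energy and put $\eta=U/K$. These definitions only reparametrize the couplings and involve no approximation.

The superfluid order parameter is defined as a Bogoliubov quasi-average. We add the source $h\sum_x(a_x^\dagger-\sqrt{\rho_x})(a_x-\sqrt{\rho_x})$ to Eq. (1) and let $L\to\infty$ before $h\downarrow0$. Statements about condensates hold for every sufficiently small $h>0$ and all $L\ge L_0(h)$. The resulting Hamiltonian minus its ground-state energy is denoted by $H\ge0$. The letters $c,C$ denote positive universal constants, which may change from line to line.

## II. Condensation in the presence of a second component

Fix a number of $b$ atoms at which the ground-state energy is attained. For $h>0$ the ground state in this sector is unique and positive by the Perron–Frobenius theorem.

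**Theorem 1.** *There is a universal $\eta_0>0$ such that, if $\eta\le\eta_0$ and*

$$
w_x\le H+\tfrac12U\rho_x\quad\text{for all }x\tag{3}
$$

*as quadratic forms, then*

$$
\langle a_A\rangle\ge c\sqrt{\rho_A},\qquad
\langle a_B\rangle\ge c\,\eta^{1/4}\sqrt{\rho_B},\qquad
\langle a_x^\dagger a_y\rangle\ge c\rho_A\quad(x,y\in A).\tag{4}
$$

All proofs are given in the Appendix. The ratio $\rho_B/\rho_A$ may be arbitrarily small, so the theorem covers arbitrarily strong density modulations.

Condition (3) limits upward fluctuations of the potential exerted by the $b$ atoms, but does not require them to be insulating. For example, let $\mu^a$ be uniform, as for $m_F=0$ atoms, and choose $\bar k=0$. Then $\rho_A=\rho_B=\rho$, and Eq. (3) holds whenever

$$
U\rho\ge C\,\frac{V^2+(U_b+J_b+\max_x|\mu_x^b|)^2}{U_b}.\tag{5}
$$

This includes equal interactions $U=V=U_b$, whatever the phase of the second component.

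## III. Supersolid to Mott-insulator transition

We now let the lattice pin the $b$ atoms with a gap $\Gamma$, in the sense that

$$
\varepsilon_x(k)-\varepsilon_x(\bar k_x)\ge\Gamma|k-\bar k_x|\quad\text{for all integers }k\ge0.
$$

One choice is $U_b=2\Gamma$ and $\mu_x^b=(\bar k_x-\frac12)U_b$. The forced supersolid of Ref. [1] corresponds to uniform $\mu^a$, $\bar k_A=0$ and $\bar k_B\ge1$.

**Theorem 2.** *For all $J,U,V,J_b,\mu^a,\bar k$ as above there is a finite $\Gamma_0$, independent of $L$ and $h$, such that the following holds for $\Gamma\ge\Gamma_0$.*

*(a) Mott crystal. For $0\le h\le U$ the ground state contains exactly $\sum_x\bar k_x$ atoms of type $b$. Changing this number costs at least $\Gamma/4$, and $\langle b_x^\dagger b_y\rangle$ decays exponentially, uniformly in $L$ and $h$.*

*(b) Forced supersolid. If $K\ge CU$, then Eq. (4) holds and $\langle n_x\rangle\le C\rho_A$, so the condensate fraction exceeds a universal constant. The density contrast obeys*

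$$
\left|\frac{\langle n_A-n_B\rangle}{\langle n_A+n_B\rangle}-\frac{\rho_A-\rho_B}{\rho_A+\rho_B}\right|\le C\eta^{1/4}.\tag{6}
$$

*If $\mu_A>\mu_B$, then $\langle n_A-n_B\rangle$ is bounded below by a positive number independent of $L$ and $h$.*

*(c) Two-component Mott insulator. Let $K\le cU$ and $h=0$, and let both $\mu_x$ have distance at least $U/4$ from $\{0,U,2U,\dots\}$. Then the ground state contains exactly $\sum_x\bar n_x$ atoms of type $a$, where $\bar n_x=\max(0,\lceil\mu_x/U\rceil)$. Changing this number costs at least $U/16$, and $\langle a_x^\dagger a_y\rangle$ decays exponentially, uniformly in $L$.*

For uniform $\mu^a$, the modulation in (b) is caused entirely by the interaction with the crystal. Part (c) shows that the threshold in Theorem 1 can be improved by at most a constant factor. The criterion $K\sim U$, familiar from Josephson arrays [14], therefore holds from fillings of order one up to the rotor limit.

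To see the effect of the admixture, take the center $\mu_A=(n-\frac12)U$ of the $n$th Mott lobe and put $\Delta=\mu_A-\mu_B$. For $\Delta=0$ we have $K=J(n-\frac12+3J/U)$, so the gas is insulating for $J\le cU/n$ and condensed for $J\ge CU/n$. For $\Delta\ge2nU$, Theorem 2 gives

$$
J\le c\sqrt{U\Delta/n}:\ \text{Mott insulator},\qquad
J\ge C\sqrt{U\Delta/n}:\ \text{forced supersolid}.\tag{7}
$$

A crystal on the $B$ sites adds $V\bar k_B$ to $\Delta$. Raising $V$ at fixed $J$ thus turns the supersolid into an alternating Mott insulator.

For uniform $\mu^a$, $\bar k_A=0$, $\bar k_B=n$ and $V\ge2U$, both thresholds in Eq. (7) are of order $\sqrt{UV}$, independently of $n$. Gutzwiller theory had indicated that strong interspecies repulsion reverses the usual shrinking of the lobes with filling [1]. In the present setting the shrinking is indeed removed, and any growth at the lobe centers is limited to a bounded factor.

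## IV. Conclusion

We have established the forced supersolid and the shift of its Mott transition for the full two-dimensional many-body problem, and have determined how the transition scales with filling and interspecies repulsion.

The results concern zero temperature. We have not evaluated the universal constants, nor shown that the window $cU<K<CU$ contains only one transition. Theorem 2 requires a large $U_b$, so for the nearly equal interactions of $^{87}$Rb we obtain only condensation, under Eq. (5). Proving the Mott property of the crystal at these couplings is a natural next step.

## Appendix

**Representation of the ground state.** A configuration $s$ lists all $n_x$ and $k_x$, and $s\pm x$ has one $a$ atom more or less at $x$. We write state vectors as $\sqrt{\pi(s)}F(s)$ with $\pi(s)=\prod_x\rho_x^{n_x}/n_x!$. Norms and scalar products $(\cdot,\cdot)$ refer to $\ell^2(\pi)$. Then

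$$
(a_xF)(s)=\sqrt{\rho_x}\,F(s+x),\qquad \pi(s)\,n_x/\rho_x=\pi(s-x).
$$

The off-diagonal elements of $-H$ are nonnegative rates. An $a$ atom jumps from $y$ to a given neighbor at rate $n_yj_y$, where $j_y=K/\rho_y$. It is lost at rate $n_yh$ and created at rate $h\rho_y$. The rates of the $b$ atoms do not depend on the $n_x$. By Eq. (2), the diagonal $D(s)$ of $H$ satisfies

$$
D(s+x)-D(s)=3j_x+h+U(n_x-\rho_x)+w_x.\tag{8}
$$

Let $\psi>0$ be the normalized ground state, which is translation invariant. Define

$$
f_x(s)=\frac{\psi(s+x)}{\psi(s)},\qquad g_x(s)=\frac{\psi(s-x)}{\psi(s)},\qquad Y_x=\frac{n_x}{\rho_x}g_x^2,
$$

with $g_x=0$ if $n_x=0$. Then $\langle Y_x\rangle=1$.

Moreover $\langle Y_x^2\rangle$ is finite at finite $L$. Indeed, $H\psi=0$ gives $hn_xg_x\le D$. All moments of the total number $N$ of $a$ atoms are finite, because the repulsion grows like $N^2$, while the source changes $N$ by one with amplitude $O(\sqrt N)$.

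We shall prove

$$
\langle f_A^{-2}\rangle+\eta^{1/2}\langle f_B^{-2}\rangle\le C.\tag{9}
$$

Since $\langle a_x\rangle=\sqrt{\rho_x}\langle f_x\rangle$ and $\langle a_x^\dagger a_y\rangle=\sqrt{\rho_x\rho_y}\langle f_xf_y\rangle$, Theorem 1 then follows from the Jensen and Cauchy–Schwarz inequalities.

**A marked atom with random drift.** Set

$$
\delta=\eta^2,\quad Q_x=j_x+K\eta^{3/4},\quad r_x=\frac K{Q_x},\quad t_0=\frac1{\delta^2Q_A},\quad\zeta=\frac U{Q_A}.
$$

Then $r_x\le\rho_x$, $r_B\le r_A$, $\frac15\le r_A\le\eta^{-3/4}$ and $\zeta=\eta r_A\le\eta^{1/4}$. We fix $0<h\le\min(U,1/t_0)$.

For each $i\ge0$, divide time into intervals of length $2^it_0$. To each interval attach an independent vector $\xi$, uniform in the disc of radius $\delta2^{-i/4}/7$ about the origin of the plane $\xi_1+\xi_2+\xi_3=0$. The drift $v(t)$ is the sum of the vectors whose intervals contain $t$, so $|v|\le\delta$.

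A *mark* is a random walker with jump rates $Q_{xz}(t)$. From an $A$ site it jumps in direction $l=1,2,3$ at rate $Q_A(1+v_l)$. From a $B$ site it jumps in each direction at rate $Q_B$. The measure $r_x$ is stationary for these jumps, whatever the drift. In addition the mark dies at rate $h$.

The Dyson series of $e^{-(T-t)H}$ defines a positive weight $W(d\omega)$ on trajectories starting from $s$ at time $t$, with $\int W(d\omega)\psi(\omega_T)=\psi(s)$. For an occupied site $x$, let $s-x$ evolve with the weight $W$, including the final factor $\psi$. Add an independent mark started at $x$, and then forget which atom is marked. The resulting measure on trajectories from $s$ has total mass $\psi(s-x)$. Let $R_x$ be its density with respect to $W(d\omega)\psi(\omega_T)$.

This density is a sum, over the possible paths of the mark, of a product of the following factors.

- A jump $y\to z$ out of the mark's site contributes $(n_y-1)/n_y$ if the mark stays, and $Q_{yz}/(n_yj_y)$ if it follows. For a loss these factors are $(n_y-1)/n_y$ and $1/n_y$. All other transitions contribute 1.
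- Between transitions, a mark at $y$ contributes the growth rate $D(s)-D(s-y)-3Q_y-h$, where $s$ is the current configuration.
- A mark that is alive at $y$ at time $T$ contributes $g_y(\omega_T)$.

For two independent drifts, with densities $R$ and $R'$, define

$$
\Theta_t(s;x,x')=\int W(d\omega)\,\psi(\omega_T)R_xR'_{x'}.
$$

Let $\mathbb E$ be the average over the drifts. The Cauchy–Schwarz inequality, applied to linear combinations of the $\mathbb ER_x$, gives

$$
\mathbb E\,\Theta_t(s;x,x')\succeq\psi(s)\,g_x(s)g_{x'}(s)\tag{10}
$$

in the order of positive semidefinite matrices indexed by the occupied sites. At $t=T$, $\Theta$ equals the right-hand side.

**Evolution of the second moment.** Introduce the vectors

$$
\Theta_{xx'}(s)=\Theta_t(s+x+x';x,x'),\qquad\Xi_x(s)=\Theta_t(s+x;x,x).
$$

They satisfy $(\Xi_x,n_x\Xi_x)=\rho_x\|\Theta_{xx}\|^2$. Let $\mathcal Q$ generate the independent jumps of the two marks, acting on the pair $(x,x')$.

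For $x\ne x'$, no transition affects both marks, and $D(s-x)+D(s-x')-D(s)=D(s-x-x')$. After one mark has died, the integral defining $\Theta$ is the total mass computed above. Hence

$$
-\partial_t\Theta_{xx'}=\mathcal L_1\Theta_{xx'}:=-H\Theta_{xx'}+(\mathcal Q\Theta)_{xx'}+2h(\psi-\Theta_{xx'}).\tag{11}
$$

Now let $x=x'$, and write $n=n_x$ and $j=j_x$. A jump $x\to z$ has the following weights:

- $(n-1)^2j/n$ if both marks stay;
- $(1-1/n)Q_{xz}$ or $(1-1/n)Q'_{xz}$ if one mark follows;
- $Q_{xz}Q'_{xz}/(nj)$ if both follow.

For losses, replace $j,Q,Q'$ by $h$. We use the identities

$$
\frac{(n-1)^2}n=\Big(1-\frac1n\Big)(n-2)+\frac1n(n-1),\qquad 2D(s-x)-D(s)=D(s-2x)-U,
$$

together with Eq. (8). They give

$$
-\partial_t\Theta_t(s;x,x)=\Big(1-\frac1n\Big)\big[(\mathcal L_1+U)\Theta_{xx}\big](s-2x)+\frac1n\big[\mathcal L_2\Xi_x\big](s-x),\tag{12}
$$

where the first term is absent for $n=1$ and

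$$
\mathcal L_2\Xi_x=-H\Xi_x+h(\psi-\Xi_x)+\sum_z\frac{Q_{xz}Q'_{xz}}{j_x}\Xi_z+\big[3j_x-6Q_x+U(n_x-\rho_x)+w_x\big]\Xi_x .
$$

The coefficients $1-1/n$ and $1/n$ in Eq. (12) match the decomposition $n^2=n(n-1)+n$ in the norm

$$
N_{xx'}=\sum_s\pi(s)\frac{n_xn_{x'}}{\rho_x\rho_{x'}}\Theta_t(s;x,x')^2=\|\Theta_{xx'}\|^2+\mathbb 1_{x=x'}\frac{\|\Xi_x\|^2}{\rho_x}.
$$

Consequently

$$
-\partial_tN_{xx'}=2(\Theta_{xx'},\mathcal L_1\Theta_{xx'})+\mathbb 1_{x=x'}\Big[2U\|\Theta_{xx}\|^2+\frac2{\rho_x}(\Xi_x,\mathcal L_2\Xi_x)\Big].\tag{13}
$$

Put $u_{xx'}=\|\Theta_{xx'}\|^2$ and $\mathcal D_{xx'}=\sum_zQ_{xz}\|\Theta_{zx'}-\Theta_{xx'}\|^2$. Since $H\ge0$,

$$
2(\Theta,\mathcal L_1\Theta)\le\mathcal Qu-\mathcal D+2h(1-u).\tag{14}
$$

For $\mathcal L_2$ we use Eq. (3) and the identities

$$
j-2Q=\frac{(Q-j)^2-Q^2}j,\qquad\frac{r^2Q^2}{\rho j}=K,\qquad\frac{r^2(Q-j)^2}{\rho j}=\sqrt\eta\,Ur^2 .
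$$

The result is

$$
\begin{aligned}
\frac{2r_x^2}{\rho_x}(\Xi_x,\mathcal L_2\Xi_x)\le{}&2K\sum_{z\sim x}\big[(1+3\delta)(\Xi_x,\Xi_z)-\|\Xi_x\|^2\big]\\
&+2Ur_x^2u_{xx}-(1-6\sqrt\eta)\,Ur_x^2\|\Xi_x\|^2+hr_x .
\end{aligned}\tag{15}
$$

To justify the differentiations, first discard all trajectories on which $N$ exceeds a cutoff. The vectors then have finite support, and the inhomogeneous terms $\psi$ are replaced by smaller nonnegative functions. The upper bounds (14) and (15) persist. The cutoff is removed in the integrated inequality (20) below by monotone convergence.

**A weight adapted to the two marks.** Write $[F]=\sum_{x,x'}r_xr_{x'}F(x,x')$, and define

$$
\chi(x,x')\propto\sum_ye^{-\delta d(x,y)-\delta d(x',y)},\qquad[\chi]=1 .
$$

This kernel is positive semidefinite, and $\ln\chi$ is $\delta$-Lipschitz in each variable. For large $L$, its diagonal value $\chi_*=\max\chi$ lies between constant multiples of $\delta^2/(r_A^2L^2)$.

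Fix $o\in A$. Let $\mathcal Q^*$ be the adjoint of $\mathcal Q$ with respect to $r_xr_{x'}$, which is again a Markov generator. Define the positive, translation-invariant weight $q_t$ by

$$
\partial_tq=\mathcal Q^*q-2hq+C_1U\delta^2Z(t)\chi,\qquad q_0=\chi,\qquad Z(t)=\frac{q_t(o,o)}{\chi_*}.\tag{16}
$$

The universal constant $C_1$ is chosen below. We claim that, for small $\eta$, fixed $T$ and large $L$,

$$
q_t(y,y')\le e^{\delta[2+d(x,y)+d(x',y')]}\,q_t(x,x'),\tag{17}
$$

$$
Z(t)\ge c\quad(t\le t_0),\qquad\mathbb E\int_0^TZ\,dt\le Ct_0,\qquad\mathbb E[q_T]\le Ce^{-2hT}.\tag{18}
$$

By Duhamel's formula, $q_t$ is a positive combination of expectations of $\chi$ under the reversed walks. Two copies of such a walk can be run independently until they are on the same sublattice, which takes at most one jump. Afterwards they can take identical steps. Their distance increases by at most one, which proves Eq. (17).

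During a time $t\le t_0$, a walk moves a mean distance of at most $C(1+\sqrt{Q_At}+\delta Q_At)\le C/\delta$. Jensen's inequality then gives $Z(t)\ge c$.

The parameter $h$ only multiplies $q_t$ by $e^{-2ht}$, so for the last two bounds we may set $h=0$. Then

$$
Z(t)=p(0,t)+C_1U\delta^2\int_0^tZ(t')\,p(t',t)\,dt'.\tag{19}
$$

Here $r_A^2L^2\chi_*\,p(t',t)$ is the probability that two marks, started at time $t'$ with the law $r_xr_{x'}\chi$, occupy the same $A$ site at time $t$. The maximum principle gives $p\le1$.

If $t-t'\ge2^{i+1}t_0$, then $(t',t)$ contains a full drift interval of level $i$. Its vector $\xi$ is independent of all drift variables used before $t'$. During this interval, generate each step of the first mark out of $A$ by a fair coin, which selects one of the direction laws

$$
(1+2\xi_l)/3\qquad\text{or}\qquad(1+2v_l-2\xi_l)/3 .
$$

The jump times do not depend on the drift, and $Q_B\ge Q_A$. Hence the number $\ell$ of steps of the first kind is at least $c2^i/\delta^2$, except with probability $e^{-c2^i/\delta^2}$.

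Condition on everything except $\xi$ and the directions of these $\ell$ steps. A coincidence of the marks then prescribes the three direction counts. Windings around the torus add only a probability $o(1)$ as $L\to\infty$ at fixed $T$.

A trinomial probability integrates to $1/[(\ell+1)(\ell+2)]$ over the probability simplex. The vector $(1+2\xi_l)/3$ has density at most $C2^{i/2}/\delta^2$ there. The coincidence probability is therefore at most $C\delta^22^{-3i/2}+o(1)$.

Given the drifts before $t'$, the mean of $p(t',t)$ is thus at most $C2^{-3i/2}+o(1)$. Its integral over $t\le T$ is at most $Ct_0$ for large $L$. Equation (19) yields

$$
\mathbb E\int_0^TZ\le Ct_0+CC_1\zeta\;\mathbb E\int_0^TZ .
$$

Since $\zeta\le\eta^{1/4}$ and $[q_T]=1+C_1U\delta^2\int_0^TZ$, Eq. (18) follows.

**Proof of Theorem 1.** Consider $I(t)=[q_tN(t)]$, and write $q_*=q_t(o,o)$. We collect the terms of $-dI/dt$ from Eqs. (13)–(16) in two groups.

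The first group is

$$
2h[q]-[q\mathcal D]-C_1U\delta^2Z\,[\chi u]+4U\sum_xr_x^2q(x,x)u_{xx}.
$$

On the hexagonal lattice, two sites at distance at most $1/\delta$ have effective resistance at most $C\ln(1/\delta)$ within a surrounding ball of radius $C/\delta$ [15]. Averaging over the $A$ sites near $x'$ gives

$$
u_{x'x'}\le C\delta^2\!\!\sum_{x\in A:\,d(x,x')\le1/\delta}\!\!u_{xx'}+C\ln\frac1\delta\sum_{\langle xz\rangle:\,d(x,x')\le C/\delta}\|\Theta_{zx'}-\Theta_{xx'}\|^2 .
$$

On these balls $q$ is comparable to $q_*$ by Eq. (17), and $\chi$ is comparable to $\chi_*$. Also $r_xQ_{xz}\ge K/2$ and $r_{x'}\le r_A$. Hence

$$
4U\sum_xr_x^2q(x,x)u_{xx}\le CU\delta^2Z\,[\chi u]+C\zeta\ln(1/\delta)\,[q\mathcal D],
$$

with $C$ independent of $C_1$. We choose $C_1\ge C$ and then $\eta_0$ small. The first group is then at most $2h[q]$.

The second group consists of the remaining terms of Eq. (15), weighted by $q(x,x)$, and of

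$$
-\sum_x\frac{r_x^2}{\rho_x}\,\partial_tq(x,x)\,\|\Xi_x\|^2 .
$$

Equations (16) and (17) give $q(x,x)=(1+O(\delta))q_*$ and $-\partial_tq(x,x)\le C\delta Q_xq_*$. Since $r_x^2Q_x/\rho_x\le K$, this group is at most

$$
q_*\Big\{-2K\sum_{\langle xz\rangle}\|\Xi_x-\Xi_z\|^2+C\delta K\sum_x\|\Xi_x\|^2-\tfrac12Ur_A^2\sum_{x\in A}\|\Xi_x\|^2+Chr_AL^2\Big\}.
$$

For $z\in B$ with neighbor $x$, we have $\|\Xi_z\|^2\le2\|\Xi_x\|^2+2\|\Xi_x-\Xi_z\|^2$. As $\delta K=\eta U$ and $r_A\ge1/5$, the second term is absorbed by half of the two negative terms. Moreover $K\ge\sqrt\eta\,Ur_A^2$. By translation invariance the group is therefore at most $U\delta^2Z\,(C-cS)$, where

$$
S(t)=\|\Xi_A\|^2+\sqrt\eta\,\|\Xi_B\|^2 .
$$

We integrate over time. Equation (16) gives $\int_0^T2h[q]\,dt\le1+C_1U\delta^2\int_0^TZ\,dt$, and so

$$
I(0)+cU\delta^2\int_0^TZS\,dt\le I(T)+1+CU\delta^2\int_0^TZ\,dt.\tag{20}
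$$

Entrywise squaring preserves the order of positive semidefinite matrices, by the Schur product theorem. Equation (10), Jensen's inequality and $\chi\succeq0$ thus imply

$$
\mathbb EI(0)\ge\big[\chi\,\langle Y_xY_{x'}\rangle\big]\ge\max\Big\{1,\ c\,\delta^2\frac{r_B^2}{r_A^2}\max_x\langle Y_x^2\rangle\Big\}.
$$

The bound 1 uses $\langle Y_x\rangle=1$ and the positivity of the covariance matrix. The other bound keeps only the diagonal terms.

At the final time,

$$
\mathbb EI(T)=\mathbb E\big[q_T\langle Y_xY_{x'}\rangle\big]\le Ce^{-2hT}\max_x\langle Y_x^2\rangle<\infty .
$$

We can therefore choose $T\ge t_0$, independently of $L$, such that $\mathbb EI(T)\le\zeta\,\mathbb EI(0)$.

Finally, the diagonal of Eq. (10) states that $\mathbb E\,\Xi_x\ge\psi/f_x$ pointwise. Hence $\mathbb ES(t)$ is at least the left-hand side of Eq. (9), for every $t$. We average Eq. (20) and use Eq. (18) with $U\delta^2t_0=\zeta$. This gives

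$$
1-\zeta+c\,\zeta\big(\langle f_A^{-2}\rangle+\sqrt\eta\,\langle f_B^{-2}\rangle\big)\le1+C\zeta ,
$$

which proves Eq. (9). ∎

**Local energy bounds.** From now on, $M$ denotes finite constants that may depend on $J,U,V,J_b,\mu^a,\bar k$, but not on $\Gamma$, $L$ or $h\le U$. For $\Gamma\ge12J_b$ and every set $X$ of sites,

$$
\sum_{x\in X}\Big(\frac U4n_x^2+\frac\Gamma2|k_x-\bar k_x|\Big)\le H+M|X|.\tag{21}
$$

To prove this, let $X_i=\{x:d(x,X)\le i\}$. Take a trial state with $n_x=0$ and $k_x=\bar k_x$ on $X_i$, and with the ground state of the restricted Hamiltonian on the complement. Comparing energies and using $|a_x^\dagger a_y+\text{h.c.}|\le n_x+n_y$ as forms, and likewise for $b$, we obtain

$$
H\ge\sum_{x\in X_i}\Big[\frac U2n_x(n_x-1)-\mu_x^an_x+\Gamma|k_x-\bar k_x|-h\rho_x\Big]-3\sum_{x\in X_{i+1}}(Jn_x+J_bk_x).
$$

Average over $i\ge0$ with weights $2^{-i-1}$. A site enters the first sum with weight $2^{-d(x,X)}$, and the second with at most twice this weight. Completing the square and using $\sum_x2^{-d(x,X)}\le C|X|$ gives Eq. (21).

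In particular $w_x\le(2V/\Gamma)(H+M)$, so Eq. (3) holds for large $\Gamma$.

If the trial state only removes the $b$ atoms from $X_i$, which cannot increase the term $Vn_xk_x$, the same argument gives

$$
\frac{U_b}4k_x^2\le H+C\frac{(U_b+J_b+\max|\mu^b|)^2}{U_b}
$$

without any pinning assumption. Since $Vk\le U_bk^2/4+V^2/U_b$, Eq. (5) implies Eq. (3).

**Insulating components.** We adapt the loop method of Refs. [5,6]. Consider either species, with annihilation operator $\hat c_x$, hopping $J'$, conserved particle number and occupations $\bar m_x+\nu_x$. Write its on-site energy as $e_x(\nu_x)+\nu_x\phi_x$. Here $\phi_x$ is a function of the other species' occupation, and $e_x$ is convex with $e_x(0)=0$ and $e_x(\nu)\ge\gamma_x|\nu|$.

Put $\lambda_x=(\bar m_x+1)/\gamma_x$ and $\gamma=\min_x\gamma_x$. Assume that

$$
48J'\sqrt{\lambda_A\lambda_B}\le1,\qquad\frac H2+\sum_x\big[e_x(\nu_x)+\nu_x\phi_x\big]\ge\frac12\sum_x\gamma_x|\nu_x|,\tag{22}
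$$

the latter for every fixed choice of integers $\nu_x\ge-\bar m_x$. We show that $H\ge\gamma/4$ on all sectors with $\sum_x\nu_x\ne0$, and that $\langle\hat c_x^\dagger\hat c_y\rangle=O(2^{-d(x,y)})$.

Regard $\nu_x>0$ as a number of bosonic particles and $-\nu_x>0$ as a number of bosonic holes. A matrix element of $\hat c_x$ is the bosonic factor $\sqrt l$, with $l$ the larger of the two values of $|\nu_x|$, times a factor $\theta$. For particles $\theta^2=1+\bar m_x/l$, and for holes $\theta^2=(\bar m_x+1)/l-1$. Both expressions decrease with $l$ and are at most $\bar m_x+1$.

In the Dyson series for $\operatorname{Tr}e^{-\beta H}$, the bosonic factors count the ways of joining the vertices by lines. The trace thus becomes a sum over closed loops, which run forward in time as particles and backward as holes. Particles and holes cannot share a site, and a site holds at most $\bar m_x$ holes. Inserting $\hat c_x^\dagger\hat c_y$ adds one open line.

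Remove one line, whose signed occupation is $\nu_x(\tau)$. The remaining configuration is still allowed, and its factors $\theta$ do not decrease. Furthermore $e(\nu+\nu')\ge e(\nu)+e(\nu')$ when $\nu\nu'\ge0$. The sum over the remaining loops and over the other species is therefore bounded by

$$
\operatorname{Tr}\mathcal T e^{-\int_0^\beta\{H+\sum_x[e_x(\nu_x)+\nu_x\phi_x]\}d\tau}\le e^{-\frac12\int_0^\beta\sum_x\gamma_x|\nu_x|d\tau}\,\operatorname{Tr}e^{-\beta H/2}.
$$

Here $\mathcal T$ denotes time ordering, and we used Hölder's inequality for traces and Eq. (22).

The removed line thus has weight at most $J'$ per jump, and $(\bar m_x+1)e^{-\gamma_x|\tau|/2}$ per stay of signed duration $\tau$. Use half of each exponent to extract the decay in the total time displacement. Every stay but the last then integrates to $8\lambda_x$. By the first condition in Eq. (22), the sum over all lines with displacement $(d,\tau)$ is $O(2^{-d}e^{-\gamma|\tau|/4})$. Since $\operatorname{Tr}e^{-\beta H/2}/\operatorname{Tr}e^{-\beta H}\to1$ as $\beta\to\infty$, the spatial decay follows.

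A configuration with $\sum_x\nu_x\ne0$ contains a loop that winds in time. Cutting this loop at time zero gives a line with $|\tau|\ge\beta$. The trace over these sectors is therefore $O(L^2e^{-\beta\gamma/4})\operatorname{Tr}e^{-\beta H/2}$. Letting $\beta\to\infty$ proves the gap.

**Proof of Theorem 2(a) and (c).** For (a), take $\phi_x=Vn_x$ and $\gamma_x=\Gamma$. On $X=\{x:\nu_x\ne0\}$ we have

$$
\nu_x\phi_x\ge-V\bar k_xn_x\ge-Un_x^2/8-M .
$$

Equation (21) then gives Eq. (22) for large $\Gamma$.

For (c), take $\phi_x=w_x$, and let $\gamma_x\ge U/4$ be the distance of $\mu_x$ from $\{0,U,2U,\dots\}$. Then $e_x(\nu)\ge U\nu^2/4$, and hence $e_x(\nu)/4+\nu w_x\ge-M|k_x-\bar k_x|$ for all $\nu\ge-\bar n_x$. For large $\Gamma$, Eq. (21) bounds $M\sum_{x\in X}|k_x-\bar k_x|$ by $H/2+U|X|/16$. This gives the second condition in Eq. (22).

For the first condition we use Eq. (2).

- If $\mu_x\ge U/4$, then $\rho_x\ge\mu_x/U$ and $\lambda_x\le36\rho_x/U$.
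- If $\mu_x\le-U/4$, then $\rho_x^2\le3K/U<1/16$. This forces $x\in B$, and gives $U\rho_x\le|\mu_x|$ and $\lambda_x\le2\rho_x/(3K)$.

In both cases $J^2\lambda_A\lambda_B\le C\max(K^2/U^2,K/U)$, which is small enough when $K\le cU$. ∎

**Proof of Theorem 2(b).** Equation (4) follows from Theorem 1, since Eq. (3) has been verified. Let $H_a$ be the Hamiltonian of the $a$ atoms alone, with potentials $\mu_x$ and no source.

Equation (21) gives $\langle n_x^2\rangle\le M$ and $\langle|k_x-\bar k_x|\rangle\le M/\Gamma$. By the Cauchy–Schwarz inequality, the $b$ hopping energy per bond and $\langle w_xn_x\rangle$ are both at least $-M\Gamma^{-1/2}$. Comparison with a trial state in which the crystal is frozen yields

$$
\langle H_a\rangle\le\inf\operatorname{spec}H_a+\epsilon L^2,\qquad\epsilon=M(h+\Gamma^{-1/2}).\tag{23}
$$

With $\alpha_x=a_x/\sqrt{\rho_x}$, and up to a constant,

$$
H_a=K\sum_{\langle xy\rangle}(\alpha_x-\alpha_y)^\dagger(\alpha_x-\alpha_y)+\frac U2\sum_x\big[(n_x-\rho_x)^2-n_x\big].
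$$

This expression has zero mean in the coherent state with $\alpha_x=1$. For $\epsilon\le U\rho_A$, Eq. (23) therefore implies

$$
\langle(n_x-\rho_x)^2\rangle\le C\rho_A,\qquad\|(\alpha_x-\alpha_y)\psi\|^2\le C\eta\rho_A\quad(x\sim y).
$$

The first bound gives $\langle n_x\rangle\le C\rho_A$. It also gives Eq. (6) when $\rho_A\ge\eta^{-1/2}$. For smaller $\rho_A$, the second bound and $\|\alpha_A\psi\|\ge c$ show that $\langle n_B\rangle/\rho_B=(1+O(\eta^{1/4}))\langle n_A\rangle/\rho_A$. This again gives Eq. (6).

It remains to prove strict modulation when $\Delta=\mu_A-\mu_B>0$. Write $H_a=H_s-\frac\Delta2(N_A-N_B)$, where $N_A,N_B$ count the $a$ atoms on the two sublattices and $H_s$ is symmetric under their exchange. Rotate the two modes of every unit cell in the ground state by a real angle $\vartheta$. Let $F(\vartheta)\ge0$ and $P(\vartheta)$ be the resulting expectations per cell of $H_s-\inf\operatorname{spec}H_s$ and of $N_A-N_B$.

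These are trigonometric polynomials whose second derivatives are bounded by $M$. Equation (23) states that $F-\Delta P/2$ is within $\epsilon$ of its minimum at $\vartheta=0$. Together with $F\ge0$, this gives

$$
|F'(0)-\Delta P'(0)/2|\le M\sqrt\epsilon,\qquad|F'(0)|\le M\sqrt{F(0)}.
$$

Using a symmetric ground state of $H_s$ as a trial state in Eq. (23) gives $F(0)\le\Delta P(0)/2+\epsilon$. Finally, $|P'(0)|=4\langle a_A^\dagger a_B\rangle\ge c\eta^{1/4}\sqrt{\rho_A\rho_B}$ by Eq. (9). For sufficiently small $\epsilon$ these inequalities yield $P(0)\ge\Delta/M$. ∎

**Derivation of Eq. (7).** Here $-\Delta\le\mu_B\le-\Delta/2$. Equation (2) gives

$$
K\,(U\rho_B+|\mu_B|)=3J^2\rho_A,\qquad U\rho_B\le\sqrt{3KU},\qquad\frac n2\le\rho_A\le n+\frac{6K}U .
$$

Thus $K\le(6J^2/\Delta)(n+6K/U)$, so $K/U$ is small when $nJ^2/(U\Delta)$ is small. Conversely, $K(\sqrt{3KU}+\Delta)\ge3nJ^2/2$ and $\Delta\ge2U$, so $K/U$ is large when $nJ^2/(U\Delta)$ is large. Parts (c) and (b) of Theorem 2 apply in the two cases.

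## References

1. P. Soltan-Panahi *et al.*, Nature Phys. **7**, 434 (2011); arXiv:1005.1276.
2. D.-S. Lühmann *et al.*, Phys. Rev. A **90**, 013614 (2014); arXiv:1401.5961.
3. S. Farhat, D. Périce, and S. Petrat, arXiv:2603.29562.
4. S. Farhat, M. Lemm, D. Périce, and S. Petrat, arXiv:2612.31448.
5. M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).
6. R. Fernández, J. Fröhlich, and D. Ueltschi, Commun. Math. Phys. **266**, 777 (2006).
7. T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).
8. J. Wojtkiewicz, K. Wohlfeld, and A. M. Oleś, arXiv:2211.13178.
9. OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.
10. I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. **26**, 1198 (1998).
11. Y. Peres and A. Sly, arXiv:1409.4490.
12. C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).
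13. O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).
14. S. Doniach, Phys. Rev. B **24**, 5063 (1981).
15. R. Lyons and Y. Peres, *Probability on Trees and Networks* (Cambridge University Press, 2016), Chap. 2.
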